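# Rigidity of $C^{2+\alpha}$ critical circle maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\alpha>0$, two $C^{2+\alpha}$ critical circle maps with the same odd criticality and the same irrational rotation number are $C^1$ conjugate. Their renormalizations converge together exponentially fast. This answers two questions of Guarino, Martens and de Melo, who proved the result for $C^4$ maps. The hypothesis $\alpha>0$ is sharp: for $C^2$ maps the renormalizations still converge together, but rigidity fails for every irrational rotation number.

## 1. Introduction

Fix an odd integer $d\ge3$. A *$C^r$ critical circle map* is an orientation-preserving $C^r$ homeomorphism $f$ of $\mathbb R/\mathbb Z$ with a single critical point, placed at $0$. Near $0$ we require $f=f(0)+\phi^d$, where $\phi$ is a $C^r$ local diffeomorphism fixing $0$.

For $r\ge2$, two such maps with the same irrational rotation number $\rho$ are conjugate by a unique orientation-preserving homeomorphism $h$ fixing $0$ ([Yo]; see [MS, Ch. IV] for this regularity). The rigidity problem asks when $h$ is smooth.

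**Previous results.**

- For real-analytic maps, $h$ is $C^1$ for every irrational $\rho$. This combines work of de Faria–de Melo [FM1, FM2], Yampolsky [Ya], Khmelev–Yampolsky [KY] and Khanin–Teplinsky [KT].
- For $C^3$ maps and $\rho$ of bounded type, $h$ is $C^{1+\beta}$ for some $\beta>0$ (Guarino–de Melo [GM]).
- For $C^4$ maps, $h$ is $C^1$ for every irrational $\rho$. It is $C^{1+\beta}$ at the critical point, and globally $C^{1+\beta}$ for almost every $\rho$ (Guarino–Martens–de Melo [GMM]).
- In general $h$ need not be $C^{1+\beta}$ for any $\beta>0$, even for analytic maps [FM1, A].

Remark 1.1 of [GMM] asks whether rigidity holds for $C^3$ maps of unbounded type. It also asks whether rigidity holds for $C^{2+\alpha}$ maps, "even for bounded combinatorics". To my knowledge both questions have remained open. We answer both. Write $p_n/q_n$ for the convergents of $\rho$.

**Theorem A.** *Let $0<\alpha\le1$, and let $f,g$ be $C^{2+\alpha}$ critical circle maps of criticality $d$ with the same irrational rotation number. Then:*

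1. *$h$ is a $C^1$ diffeomorphism.*
2. *$|h'(x)-h'(0)|=O(|x|^\beta)$ for some $\beta=\beta(\alpha,d)>0$.*
3. *If $\limsup \frac1n\log q_n<\infty$, then $h'$ is Hölder continuous. This condition holds for bounded type and for almost every $\rho$.*

Renormalization $R$ and the distances $\operatorname{dist}_k$ are defined in §2.

**Theorem B.** *If $f,g$ are $C^2$ critical circle maps of criticality $d$ with the same irrational rotation number, then $\operatorname{dist}_2(R^nf,R^ng)\to0$. If they are $C^{2+\alpha}$, this distance is $O(\lambda^n)$ for some $\lambda=\lambda(\alpha,d)<1$.*

**Theorem C.** *For every irrational $\rho$ there is a $C^2$ critical circle map of criticality $d$ and rotation number $\rho$ that is not $C^1$ conjugate to any $C^{2+\alpha}$ critical circle map, for any $\alpha>0$.*

Non-integer criticality, also mentioned in [GMM], is not treated here.

**Method and credit.** We start from Todd's treatment of $C^{2+\alpha}$ unimodal maps [T]. He replaces negative Schwarzian derivative by geometric decay, with depth, of the sums $\sum_j|f^jT|^{1+\alpha}$. He controls long saddle-node cascades by a Yoccoz lemma obtained from $C^2$ approximation by holomorphic maps. Sections 3 and 4 carry this to the circle, using the Herman–Świątek argument [H, Ś] and an approximation in the spirit of [FM1].

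The main step is §5, which turns the Yoccoz lemma into a Lipschitz comparison of two cascades. It uses only two derivatives, and it needs a priori bounds for only one of the two systems. The corresponding estimate in [GMM] requires $C^3$ bounds and negative Schwarzian derivative for both. We borrow from [GMM] the idea of synchronizing orbits by an order argument.

Shadowing by analytic pairs (§6) is the strategy of [GM], although our construction is different. Section 7 proves directly the version of the criteria of [FM1, KT] that we need. Theorem C has an analogue for diffeomorphisms, due to Herman (see [LW]). For related unimodal phenomena see [CMMT].

## 2. Notation and the analytic theorem

**Normal form.** We use the same letter for a circle map and its lift. Fix a $C^\infty$ lift $Q$ of a circle homeomorphism with $Q(x)=x^d$ on $[-\frac14,\frac14]$ and $Q'>0$ off $\mathbb Z$. The $C^r$ diffeomorphism $\Pi=Q^{-1}\circ(f-f(0))$ conjugates $f$ to a map $\Phi\circ Q$, where $\Phi$ is a $C^r$ circle diffeomorphism. Conversely, $\Phi\circ Q$ is $C^r$ conjugate to the critical circle map $Q\circ\Phi$.

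We therefore assume $f=\Phi\circ Q$ with $\Phi\in C^2$. For Theorem B this reduction is justified at the end of §6.

**Constants.** The letters $C,c$ denote positive constants depending only on $d$, as do the constants implicit in $\asymp$. A *definite* neighbourhood has size at least such a constant. Constants $C_f$ may depend on $f$. All statements about level $n$ are made for $n\ge n_0(f)$.

A map is *regular near* a real interval if, on a definite complex neighbourhood, it is holomorphic, injective, real-symmetric and bounded by $C$, with derivative of modulus $\asymp1$.

**Partitions.** Intervals $[x,y]$ are unordered. Put
$$A_n=f^{q_n}-p_n,\qquad m_n(x)=|A_nx-x|,\qquad \ell_n=A_n(0),$$
$$I_n=[0,\ell_n],\qquad W_n=I_n\cup I_{n+1}.$$
Index the partial quotients so that $q_{n+2}=a_nq_{n+1}+q_n$. The intervals $f^iI_n$ ($0\le i<q_{n+1}$) and $f^iI_{n+1}$ ($0\le i<q_n$) are the atoms of a partition $\mathcal P_n$ of the circle. Combinatorial statements about these objects can be checked on the rigid rotation.

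**Pairs.** A *pair* $\zeta=(\eta,\xi)$ consists of strictly increasing $C^2$ maps $\eta$ on $[0,1]$ and $\xi$ on $[-s,0]$ with
$$\eta(0)=-s<0,\qquad \xi(0)=1,\qquad \eta(1)=\xi(-s)\in(0,1).$$
Its *height* is the integer $a$ with $\eta^{a+1}(1)<0<\eta^a(1)$. Its renormalization is
$$R\zeta=\big(x\mapsto -s^{-1}\eta^a\xi(-sx),\ \ x\mapsto -s^{-1}\eta(-sx)\big).$$

Two infinitely renormalizable pairs have the *same rotation number* if their sequences of heights agree. Identifying $-s$ with $1$ turns a pair into a circle homeomorphism. So, by Poincaré's theorem, the orbits of $0$ under two such pairs are ordered in the same way. Set
$$\operatorname{dist}_k(\zeta,\tilde\zeta)=\max\big\{\|\eta-\tilde\eta\|_{C^k[0,1]},\ \|\xi(-s\,\cdot)-\tilde\xi(-\tilde s\,\cdot)\|_{C^k[0,1]}\big\}.$$

The pair $R^nf=\zeta_n=(\eta_n,\xi_n)$ is given by
$$\eta_n(x)=A_{n+1}(\ell_nx)/\ell_n,\qquad \xi_n(x)=A_n(\ell_nx)/\ell_n,\qquad s_n=|\ell_{n+1}/\ell_n|.$$
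It has height $a_n$, and $R\zeta_n=\zeta_{n+1}$.

An *analytic critical commuting pair* is a pair whose maps extend holomorphically, commute near $0$, and have $0$ as their only critical point, of order $d$. Such pairs carry the topology of uniform convergence on complex neighbourhoods. Apart from topological conjugacy and textbook facts, we quote only the following result.

**Theorem 2.1** ([FM2, Ya, KY], as stated in [GM, Theorem 2.3] and [GMM, Theorem 2.8]). *There is $\lambda_0=\lambda_0(d)<1$ with the following property. For every compact set $\mathcal K$ of analytic critical commuting pairs there is $C_{\mathcal K}$ such that*
$$\operatorname{dist}_0(R^m\zeta,R^m\tilde\zeta)\le C_{\mathcal K}\lambda_0^m$$
*whenever $\zeta,\tilde\zeta\in\mathcal K$ have the same irrational rotation number.*

Those papers normalize by Möbius maps. Their $C^0$ distance is equivalent to ours for pairs with $s\asymp1$ and bounded $C^1$ norm, which is the only case we use.

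## 3. Real bounds

We include the proof because we need universal constants for $C^2$ maps.

**Lemma 3.1.** *There is $\kappa=\kappa(d)<1$ such that, for all $x$:*

- (a) *$m_n(y)\asymp m_n(x)$ for $y\in[A_n^{-1}x,A_nx]$;*
- (b) *$m_{n+k}(x)\le C\kappa^km_n(x)$ for $k\ge0$;*
- (c) *$Df^i(x)\le C\,m_n(f^ix)/m_n(x)$ for $0\le i\le q_{n+1}$;*
- (d) *$|I_{n+1}|\asymp|A_nI_{n+1}|\asymp|I_n|$.*

*Proof.* For consecutive intervals $L,J,L'$ with union $T$, let
$$\operatorname{cr}=\frac{|L||L'|}{|L\cup J||J\cup L'|}.$$
A $C^2$ diffeomorphism increases $\operatorname{cr}$ by a factor at most $\exp(o(|T|))$ [MS, §IV.2]. The map $x^d$ does not increase it when $0\notin\operatorname{int}T$. In all cases $x^d$ increases it by a factor at most $C$, since its mean slope on an interval $I$ is comparable to $\max_I|x|^{d-1}$.

Let $T\subset[A_n^{-1}x,A_n^2x]$. The intervals $f^jT$, $0\le j<2q_{n+1}$, overlap with bounded multiplicity, and their lengths tend uniformly to zero with $n$. Hence
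$$\operatorname{cr}(f^iL,f^iJ,f^iL')\le C\operatorname{cr}(L,J,L')\qquad(0\le i\le2q_{n+1}).\tag{3.1}$$

(a) Drop the index $n$. Let $\operatorname{cr}(x)$ refer to the endpoints $A^{-1}x,x,Ax,A^2x$. At a minimum point $z$ of $m$ we have $\operatorname{cr}(z)\ge1/4$. By (3.1), $\operatorname{cr}(A^{-1}z)\ge c$, so $m(A^{-1}z)\le Cm(z)$.

For $y\in[A^{-1}z,z]$ this gives $m(y)\le C\min m$, and thus $\operatorname{cr}(y)\ge c$. Every point enters $[A^{-1}z,z]$ within $2q_{n+1}$ iterates. So $\operatorname{cr}\ge c$ everywhere, which gives $m(A^{\pm1}x)\asymp m(x)$. For $y\in[x,Ax]$, use $[y,Ay]\subset[x,A^2x]$ and $[x,Ax]\subset[A^{-1}y,Ay]$.

(b) We have $[x,A_{n+2}^2x]\subset[x,A_nx]$ and $[x,A_{n+1}x]\subset[x,A_n^{-1}x]$. By (a), $(1+c)m_{n+2}\le m_n$ and $m_{n+1}\le Cm_n$.

(c) In (3.1) take $J=[x,A_nx]$ and $L'=A_nJ$. Let $L$ shrink to $x$, and use (a).

(d) For $x\in I_n$ we have $m_n(fx)\asymp\Phi'(0)|I_n|^d$ and $Df(x)\le C\Phi'(0)|x|^{d-1}$. Applying (c) at $fx$ gives
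$$DA_{n+1}(x)\le C(|x|/|I_n|)^{d-1}.$$
The interval $[0,A_{n+1}^{-1}0]\subset I_n$ has length $\asymp|I_{n+1}|$ and is mapped onto $I_{n+1}$. Therefore $|I_{n+1}|\ge c|I_n|$. The reverse bound follows from (b).

Finally, $f^{q_{n+1}-q_n}$ maps $A_nI_{n+1}\subset I_n$ onto $A_{n+1}I_{n+1}$, which has length $\asymp|I_{n+1}|$. Its derivative there is at most $C$, by (a) and (c). ∎

## 4. Holomorphic models

Let $\omega(t)=t+\sup_{|x-y|\le t}|\Phi''(x)-\Phi''(y)|$. Put
$$e_n=C_f\,\omega(C_f\kappa^n)$$
with $C_f$ sufficiently large. Then $e_n$ decreases to $0$, and $e_n=O(\kappa^{\alpha n})$ if $\Phi\in C^{2+\alpha}$.

**Proposition 4.1.**

- (a) *On definite neighbourhoods of their domains, $\eta_n(x)=\psi(x^d)$ and $\xi_n(x)=\chi(x^d)$. There are maps $\psi^*,\chi^*$, regular near $[0,1]$ and $[-s_n^d,0]$ respectively, with nonpositive Schwarzian derivative on the real line. They agree with $\psi,\chi$ at $0$ and are $e_n$-close to them in $C^2$ on definite real neighbourhoods of these intervals.*
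- (b) *Let $(I,q)$ be $(I_n,q_{n+1})$ or $(I_{n+1},q_n)$, and let $1\le i\le k\le q$. After affine rescaling to $[0,1]$, the map $f^{k-i}:f^iI\to f^kI$ and its inverse have $C^2$ norm at most $C$. If $\Phi\in C^\infty$, the same holds in $C^3$.*

*Proof.* It suffices to treat $\eta_n$ and $I_n$. Indeed, $\xi_n$ is a rescaled restriction of $\eta_{n-1}$, and $I_{n+1}\subset I_{n-1}$.

Let $q=q_{n+1}$ and $T=[A_n^{-1}0,\ A_nA_{n+1}^{-1}0]\supset I_n$. The only critical point of $f^q$ interior to $T$ is $0$. Applying $Q$ and $\Phi$ alternately gives intervals
$$U_0=Q(T),\quad U_1=\Phi(U_0),\quad U_2=Q(U_1),\quad\dots,\quad U_N=f^qT.$$
By Lemma 3.1, $\sum|U_j|\le C_f$ and $\max|U_j|\le C_f\kappa^n$.

Mark the image of $0$ in each $U_j$. It divides $U_j$ into comparable parts, by Lemma 3.1(a) and because $\Phi$ is almost affine on small intervals. So the increasing Möbius chart $U_j\to[-1,1]$ sending the marked point to $0$ has bounded distortion. In these charts, let $\phi_j$ be the inverse branch $U_j\to U_{j-1}$. It fixes $-1,0,1$.

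*Models of the factors.* If the branch is a $d$-th root, then $\phi_j$ extends to a univalent self-map of
$$\Omega=(\mathbb C\setminus\mathbb R)\cup(-1,1).$$
In this case put $\phi_j^*=\phi_j$.

Otherwise the branch is a restriction of $\Phi^{-1}$, or of $Q^{-1}$ away from its singularities. Put $\phi_j^*=\mathrm{id}$. We claim that
$$\|\phi_j-\mathrm{id}\|_{C^2[-1,1]}\le\varepsilon_j:=C_f|U_j|\,\omega(C_f|U_j|).\tag{4.1}$$
Rescale the branch affinely to a self-map $\phi$ of $[-1,1]$. Then $|\phi''|\le C_f|U_j|$, and the oscillation of $\phi''$ has a bound of the form $\varepsilon_j$. The Möbius map $M$ agreeing with $\phi$ at the endpoints and the marked point satisfies $|M'''|\le C_f|U_j|^2$. By Rolle's theorem, $\phi-M$ and its first two derivatives each vanish somewhere. This proves (4.1), since $M$ is the identity in our charts.

If $\Phi\in C^\infty$, then also $|\phi'''|\le C_f|U_j|^2$, so (4.1) holds in $C^3$.

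*Composition.* By Lemma 3.1(a),(d), there is $r=r(d)<1$ such that $[-r,r]$ contains a definite neighbourhood of $f^qI_n$ in the last chart. Put
$$\Psi_j=\phi_j\circ\dots\circ\phi_N,\qquad \Psi_j^*=\phi_j^*\circ\dots\circ\phi_N^*,\qquad \Psi_{N+1}=\mathrm{id}.$$
Any composition of the $\phi_i^*$ is a self-map of $\Omega$ fixing $0$. By the Schwarz lemma it maps $[-r,r]$ into itself, and its derivatives are uniformly bounded on compact subsets of $\Omega$.

With $\Gamma_i=\phi_j^*\circ\dots\circ\phi_{i-1}^*$, we have
$$\Psi_j-\Psi_j^*=\sum_{i=j}^N\big(\Gamma_i\circ\phi_i-\Gamma_i\circ\phi_i^*\big)\circ\Psi_{i+1}.$$
Suppose that $\|\Psi_i-\Psi_i^*\|_{C^2[-r,r]}\le(1-r)/4$ for all $i>j$. Then the $i$-th term has $C^2$ norm at most $C\varepsilon_i$. Since $\sum\varepsilon_i\le C_f\omega(C_f\kappa^n)\to0$, downward induction gives
$$\|\Psi_j-\Psi_j^*\|_{C^2[-r,r]}\le C\sum_i\varepsilon_i\qquad\text{for all }j.$$
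The same argument works in $C^3$ when $\Phi\in C^\infty$.

By Lemma 3.1(c), $\Psi_j'\ge c$. This proves (b). It also shows that $\Psi_1^*$ lies in a fixed compact family of univalent maps. So its inverse is regular near $\Psi_1^*[-r,r]$, and the $C^2$ estimate passes to the inverses.

Undoing the charts gives $\psi^*$. It is a composition of Möbius maps and $d$-th powers, so its Schwarzian derivative is nonpositive. ∎

**Corollary 4.2.** *Write $F=\eta_n$, $u(x)=x-F(x)$ and $a=a_n$.*

- (F1) *$\|F\|_{C^2}\le C$ and $F'(x)\asymp x^{d-1}$. The numbers $u(0)$, $u(1)$ and $F^a(1)$ are all $\asymp1$.*
- (F2) *$|F''(x)-F''(y)|\le C(|x-y|+e_n)$. The $C^2$ bound and this estimate also hold for $\xi_n$.*
- (F3) *There is $a_*=a_*(d)$ such that, if $a\ge a_*$, there is a point $p$ with*
$$u'(p)=0,\qquad u''\ge c\ \text{ on }[p-c,p+c]\subset(0,1),\qquad u(x)\ge u(p)+c(x-p)^2\ \text{ on }[0,1].$$

*Proof.* (F1) and (F2) follow from Proposition 4.1 and Lemma 3.1(d).

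Suppose no constants work in (F3). Take a sequence of counterexamples with $a\to\infty$, $e_n\to0$ and $c\to0$. A subsequence converges in $C^2$ to an analytic map $F_\infty=\psi_\infty(x^d)$ with negative Schwarzian derivative on $(0,1]$. Since $\min u\le1/a$, the function $u_\infty\ge0$ has a zero $p$. By (F1), $p$ is interior, so $F_\infty'(p)=1$.

If $u_\infty''(p)=0$, then $F_\infty'''(p)<0$, and $u_\infty$ changes sign. Hence $u_\infty''(p)>0$. There is no second zero, because the minimum principle would give $F_\infty'>1$ between two fixed points. Thus (F3) holds with fixed constants along the tail of the subsequence, a contradiction. ∎

## 5. Comparing two saddle-node cascades

**Proposition 5.1.** *There is $\varepsilon_*=\varepsilon_*(d)>0$ with the following property. Write $\zeta_n=(F,\xi)$ and $a=a_n$. Let $\tilde\zeta=(G,\tilde\xi)$ be any pair with the same rotation number, and suppose that*
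$$\varepsilon:=\operatorname{dist}_2(\zeta_n,\tilde\zeta)+e_n\le\varepsilon_*.$$
*Then:*

- (i) *$\operatorname{dist}_2(R\zeta_n,R\tilde\zeta)\le C\varepsilon$.*
- (ii) *For $x\in[F(1),1]$, $y\in[G(1),1]$ and $0\le k\le a$,*
$$|F^kx-G^ky|+\Big|\log\frac{DF^k(x)}{DG^k(y)}\Big|\le C(\varepsilon+|x-y|).$$
- (iii) *For the same $x$ and $k$, $DF^{a-k}(F^kx)\le Ca^2$.*

The constants do not depend on $a$.

*Proof.* For bounded $a$, all three statements follow from (F1), (F2) and the chain rule. We therefore assume that $a$ exceeds a large constant.

Put $u=\mathrm{id}-F$ and $v=\mathrm{id}-G$. If $Fx\ge0$, then $x\ge c$. So $Fx-Fz\asymp x-z$ for $z\in[Fx,x]$. Since $u(z)=(z-Fx)+(Fx-Fz)$, we obtain
$$u(z)\asymp u(x)\qquad\text{for }z\in[Fx,x]\subset[0,1].\tag{5.1}$$
The same holds for $G$ and $v$.

**Step 1: aligning the minima.** The function $v$ satisfies (F3) at a point $\tilde p$ with $|\tilde p-p|\le C\varepsilon$. Both minimum values are at most $1/a$. By (5.1), $v\ge c$ on $[0,G^{-1}0]\cup[G(1),1]$. Hence a definite neighbourhood of $p$ misses this set.

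Choose a diffeomorphism $\tau$ supported in that neighbourhood, with $\|\tau-\mathrm{id}\|_{C^3}\le C\varepsilon$, and equal to translation by $\tilde p-p$ on a smaller definite neighbourhood of $p$. Replace $G$ by $\tau^{-1}G\tau$.

This leaves $\tilde\xi$ and $R\tilde\zeta$ unchanged. It changes $G$ by $O(\varepsilon)$ in $C^2$, by (F2), and it changes the left side of (ii) by $O(\varepsilon)$. After multiplying $\varepsilon$ by a constant, we may thus assume $\tilde p=p$.

Write $\nu=u(p)$ and $\tilde\nu=v(p)$. By (F3) and Taylor's formula,
$$u\asymp\nu+(x-p)^2,\qquad v\asymp\tilde\nu+(x-p)^2,\qquad |u'|\le C\sqrt u,\tag{5.2}$$
$$|v-u-(\tilde\nu-\nu)|\le C\varepsilon u.\tag{5.3}$$

**Step 2: the Yoccoz estimates.** By (5.1), $\int_{Fx}^x dz/u\asymp1$. Therefore
$$a\asymp\int_0^1\frac{dz}{u}\asymp\nu^{-1/2}.$$
The same holds for $\tilde\nu$. Thus $u\asymp v$ on $[0,1]$.

Set $b=a-2$ and $\langle k\rangle=1+\min(k,b-k)$. Take $x_0\in[F(1),1]$ and $y_0\in[G(1),1]$, and put $x_k=F^kx_0$ and $y_k=G^ky_0$. Integrating (5.2) gives
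$$1+\min\Big(\int_0^x\frac{dz}u,\ \int_x^1\frac{dz}u\Big)\asymp u(x)^{-1/2}.$$
Consequently
$$u(x_k)\asymp v(y_k)\asymp\langle k\rangle^{-2}\qquad(0\le k\le b).\tag{5.4}$$

When $Fx\ge0$, Taylor's formula gives
$$u(Fx)=F'(x)u(x)\big(1-u(x)N_F(x)\big),$$
where
$$N_F(x)=\frac1{F'(x)}\int_0^1(1-t)F''(x-tu(x))\,dt.$$
Here $|N_F|\le C$, and $1-uN_F\asymp1$ by (5.1). As long as $x_k\ge0$, it follows that
$$\log DF^k(x_0)=\log\frac{u(x_k)}{u(x_0)}-\sum_{j<k}\log\big(1-u(x_j)N_F(x_j)\big).\tag{5.5}$$
Since $\sum_{j<k}u(x_j)\le1$, we get $DF^k(x_0)\asymp u(x_k)$. Together with $u\ge ca^{-2}$ and $F'\le C$, this proves (iii). The same formulas hold for $G$.

**Step 3: comparison when both ends are controlled.** Put
$$\delta=\varepsilon+|x_0-y_0|+|x_b-y_b|.$$
Define a continuous decreasing function $\Theta$ on $[0,1]$ by requiring that $\Theta(1)=0$, that $\Theta$ be affine on $[F(1),1]$, and that $\Theta\circ F=\Theta+1$. It is piecewise $C^1$, and $|\Theta'|\asymp1/u$ by Step 2.

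Let $E_k=\Theta(y_k)-\Theta(x_k)$. By (5.1), $u\ge c$ on $[x_0,y_0]$ and on $[x_b,y_b]$. Thus $|E_0|+|E_b|\le C\delta$.

For $k<b$ we have $Gy_k\ge G^{-1}(0)\ge c$, so $Fy_k>0$. Therefore
$$E_{k+1}-E_k=\Theta(Gy_k)-\Theta(Fy_k)=r_k\,(v-u)(y_k),$$
where $r_k\asymp\langle k\rangle^2$ by (5.1) and (5.4). By (5.3),
$$E_{k+1}-E_k=r_k(\tilde\nu-\nu)+O(\varepsilon).$$
Summing, and using $\sum r_k\asymp b^3$, we find
$$|\tilde\nu-\nu|\le C\delta b^{-2}\le C\delta\nu.$$
Hence $|u-v|\le C\delta u$ everywhere, and $|E_{k+1}-E_k|\le C\delta$. Summing from the nearer end gives $|E_k|\le C\delta\langle k\rangle$. Equivalently,
$$\int_{[x_k,y_k]}\frac{dz}{u}\le C\delta\langle k\rangle.$$

On $[x_k,y_k]$, (5.2) and (5.4) give $u\le C\langle k\rangle^{-2}$ and $|u'|\le C\langle k\rangle^{-1}$. It follows that
$$|x_k-y_k|+\Big|\log\frac{u(x_k)}{v(y_k)}\Big|\le C\delta.$$
By (F2), also $|N_F(x_k)-N_G(y_k)|\le C\delta$. So the $j$-th terms of the sums (5.5) for $F$ and $G$ differ by at most $C\delta u(x_j)$. We conclude that
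$$|x_k-y_k|+\Big|\log\frac{DF^k(x_0)}{DG^k(y_0)}\Big|\le C\delta\qquad(0\le k\le b).\tag{5.6}$$

Finally,
$$\frac{D^2F^b}{DF^b}(x_0)=\sum_{k<b}\frac{F''}{F'}(x_k)\,DF^k(x_0),\qquad \sum_{k<b}DF^k(x_0)\le C,$$
and likewise for $G$. By (5.6) and (F2), the first two derivatives of $F^b$ at $x_0$ and of $G^b$ at $y_0$ are bounded and differ by at most $C\delta$.

**Step 4: the rotation number controls the far end.** For $t\in[0,1]$ put
$$X(t)=\xi(-st),\qquad \tilde X(t)=\tilde\xi(-\tilde st),\qquad Y=G^b\circ\tilde X-F^b\circ X.$$
Step 3 gives $|Y'|+|Y''|\le C(\varepsilon+|Y|)$ pointwise. By Gronwall's inequality,
$$\|Y\|_{C^2}\le C(\varepsilon+\min|Y|).\tag{5.7}$$

We claim that $\min|Y|\le M\varepsilon$ for a large constant $M$. If not, $Y$ has constant sign. Suppose first that $Y>M\varepsilon$. Since $F^bX$ and $F^{b+1}X$ are at least $c$, (F1) gives
$$G^a\circ\tilde X-F^a\circ X\ge(cM-C)\varepsilon.$$
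Let $P=F^a\circ\xi$ and $\tilde P=G^a\circ\tilde\xi$. The map $P$ is increasing and $C$-Lipschitz, and $|s-\tilde s|\le\varepsilon$. So, for $M$ large,
$$z\in[-s,0],\quad \tilde z\in[-\tilde s,0],\quad \tilde z\ge z-\varepsilon\quad\Longrightarrow\quad\tilde P(\tilde z)\ge P(z)+\varepsilon.$$

Iterate $0$ under the return map that equals $P$ on $[-s,0]$ and $F$ on $(0,P(0)]$. Call this orbit $z_j$, and define $\tilde z_j$ similarly. The two orbits have the same sequence of signs, because the rotation numbers agree. The branch $F$ has negative image, so it is always preceded by $P$. Induction now gives
$$\tilde z_j\ge z_j+\varepsilon\ \text{ after a $P$-step},\qquad \tilde z_j\ge z_j-\varepsilon\ \text{ after an $F$-step}.$$

The orbit $z_j$ is dense, and $0$ is interior to the image of $P$. So some $P$-step lands in $(-\varepsilon,0)$. Then $z_j<0<\tilde z_j$, a contradiction. If $Y<-M\varepsilon$, reverse the inequalities and use a point of $(0,\varepsilon)$. This proves the claim.

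By (5.7), $\|Y\|_{C^2}\le C\varepsilon$. In particular $|F^a(1)-G^a(1)|\le C\varepsilon$. The two functions of $t$ that represent $R\zeta_n$ in $\operatorname{dist}_2$ are
$$-s^{-1}F^2(F^bX(t))\qquad\text{and}\qquad -s^{-1}F(tF^a(1)).$$
So (i) follows from (F2).

For (ii), write $x=X(t)$. Since $DG^b\le C$ on $[G(1),1]$,
$$|F^bx-G^by|\le|Y(t)|+C|\tilde X(t)-y|\le C(\varepsilon+|x-y|).$$
Now (5.6) gives (ii) for $k\le b$. The last two iterates are applied at points that are at least $\min(F^a(1),G^a(1))\ge c$, so the chain rule covers them. ∎

## 6. Analytic shadows and the proof of Theorem B

The models of Proposition 4.1 need not commute, and they need not have the correct rotation number. We correct both defects.

**Proposition 6.1.** *There is a compact set of analytic critical commuting pairs that contains, for each large $n$, a pair $\zeta_n^{\rm an}$ with the same rotation number as $\zeta_n$ and with*
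$$\operatorname{dist}_2(\zeta_n,\zeta_n^{\rm an})\le C\sqrt{e_n}.$$

*Proof.* Drop the index $n$. All neighbourhoods below are definite, and we shrink them finitely many times. Put
$$\eta^*(z)=\psi^*(z^d),\qquad \xi^*(z)=\chi^*(z^d),\qquad \gamma^*=\chi^*\circ(\psi^*)^{-1}.$$
The map $\gamma^*$ is regular near $-s$ and sends $-s$ to $1$. Near $0$ we have $\gamma^*\circ\eta^*=\xi^*$.

On a real neighbourhood of $-s$, the map $\gamma^*$ is $Ce$-close to $\gamma=\xi\circ\eta^{-1}$. Since $A_n$ and $A_{n+1}$ commute, $\eta\circ\gamma=\xi$. Hence
$$|\eta^*\circ\gamma^*-\xi^*|\le Ce\quad\text{on a real neighbourhood of }-s.\tag{6.1}$$

**A gluing chart.** We construct an increasing map $Z$, regular near $[-s,1]$, with $Z(0)=0$ and $Z\circ\gamma^*=Z+1$ near $-s$.

Set $S(z)=z$ near $-s$ and $S(z)=(\gamma^*)^{-1}(z)+1$ near $1$. Interpolate on the real interval, with $S'\asymp1$ and bounded $C^3$ norm. Extend to the plane by $S(x)+iyS'(x)$ in the middle, joining this to the holomorphic formulas at the ends by a partition of unity in $x$.

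The extension is real-symmetric and has bounded $C^2$ norm. At a real point its differential is multiplication by $S'(x)$. It is therefore a $2$-quasiconformal diffeomorphism on a neighbourhood of $[-s,1]$.

Restrict the Beltrami coefficient of $S^{-1}$ to a thin definite rectangle $[-s,1-s]\times(-c,c)$. It vanishes near both vertical sides. Extend it by zero vertically and then with period $1$. Let $S_1$ solve the resulting Beltrami equation, fixing $0,1,\infty$. Then $S_1$ is real-symmetric and commutes with $z\mapsto z+1$.

The map $Z=S_1\circ S-S_1(S(0))$ is conformal near $[-s,1]$ and satisfies the required equation. It is regular, by compactness of normalized quasiconformal maps and the Koebe distortion theorem.

**An analytic circle map.** Put $t_0=Z(-s)$, so that $Z(1)=t_0+1$. Define
$$H^*=Z\xi^*Z^{-1}\ \text{ near }[t_0,0],\qquad H^*=Z\eta^*Z^{-1}+1\ \text{ near }[0,t_0+1].$$
The two formulas agree near $0$. So $H^*$ is holomorphic near $[t_0,t_0+1]$, and $(H^*)'(t)\asymp t^{d-1}$ on this interval.

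The same formulas with $\xi,\eta$ define a lift $\hat H$ of a circle homeomorphism. On $[t_0,t_0+1]$ we have $|\hat H-H^*|\le Ce$.

The function
$$E(t)=H^*(t+1)-H^*(t)-1$$
is holomorphic and bounded near $t_0$. By (6.1) it is $O(e)$ on the real axis. By the two-constants theorem, $|E|\le C\sqrt e$ on a definite disc $|t-t_0|\le2r$. For $t_0<\operatorname{Re}t<t_0+1$, set
$$B(t)=\frac1{2i}\int_{t_0-ir}^{t_0+ir}E(z)\cot\pi(z-t)\,dz.$$
Bending the contour into the left or right half-circle continues $B$ across $t_0$ or $t_0+1$, respectively. Thus $B$ is holomorphic, real-symmetric and $O(\sqrt e)$ near $[t_0,t_0+1]$. The residue theorem gives $B(t+1)-B(t)=E(t)$.

Let $V$ be a real trigonometric polynomial of period $1$ and degree at most $d$, with coefficients $O(\sqrt e)$ and the same $d$-jet at $0$ as $B$. For real $\sigma$, put
$$H=H^*-B+V+\sigma.$$
Then $H(t+1)=H(t)+1$. Also $|(V-B)'(t)|\le C\sqrt e\,|t|^d$, so $H'\asymp t^{d-1}$ on $[t_0,t_0+1]$. Hence $H$ is the lift of an analytic critical circle map of criticality $d$. By monotonicity and continuity of the rotation number, some $|\sigma|\le C\sqrt e$ gives $H$ the rotation number of $\hat H$.

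**The pair.** The maps $Z^{-1}\circ(H-1)\circ Z$ and $Z^{-1}\circ H\circ Z$ commute near $0$. They are $C\sqrt e$-close to $\eta^*$ and $\xi^*$ on complex neighbourhoods of $[0,1]$ and $[-s,0]$. Normalizing by a homothety of ratio $1+O(\sqrt e)$ gives $\zeta^{\rm an}$, which has the rotation number of $\zeta$.

These pairs are uniformly bounded on definite neighbourhoods, so they form a normal family. Their derivatives are $\asymp x^{d-1}$, and they satisfy $s\asymp1$ and $c\le\eta(1)\le1-c$. Every limit is therefore again an analytic critical commuting pair. ∎

*Proof of Theorem B.* Use tildes for the objects of $g$, and let $e_n$ be the larger of the two error sequences. Iterating Proposition 5.1(i) gives $L=L(d)>1$ such that
$$\operatorname{dist}_2(\zeta_{n+m},R^m\zeta_n^{\rm an})\le L^{m+1}\sqrt{e_n},$$
provided the right side is at most $\varepsilon_*/2$. The same holds for $g$. Under this proviso, Theorem 2.1 gives
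$$\operatorname{dist}_0(\zeta_{n+m},\tilde\zeta_{n+m})\le2L^{m+1}\sqrt{e_n}+C_{f,g}\lambda_0^m.$$

For $C^2$ maps, let $n\to\infty$ and then $m\to\infty$. This proves convergence in $\operatorname{dist}_0$.

For $C^{2+\alpha}$ maps, choose $\theta=\theta(\alpha,d)>0$ with $L^\theta\kappa^{\alpha(1-\theta)/2}<1$. Given a large $N$, take $m=\lfloor\theta N\rfloor$ and $n=N-m$. This gives exponential convergence at a rate depending only on $\alpha$ and $d$.

The models of Proposition 4.1 have bounded $C^3$ norm. Interpolating their difference between $C^0$ and $C^3$ gives
$$\operatorname{dist}_2(\zeta_N,\tilde\zeta_N)\le C\big(\operatorname{dist}_0(\zeta_N,\tilde\zeta_N)+e_N\big)^{1/3}.$$

Finally, returning from the normal form to the original coordinate conjugates $\zeta_N$ by a map that is $C_f\kappa^N$-close to the identity in $C^2$. By (F2), this changes $\zeta_N$ by at most $C_fe_N$ in $\operatorname{dist}_2$. ∎

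## 7. Proof of Theorem A

Call a sequence *exponentially small* if it is $O(\mu^n)$ for some $\mu=\mu(\alpha,d)<1$. The implied constant may depend on $f$ and $g$. By Theorem B, the sequence $\varepsilon_n=\operatorname{dist}_2(\zeta_n,\tilde\zeta_n)+e_n$ is exponentially small.

We will use the following consequence of Lemma 3.1(a),(b), valid for both maps:
$$|\Delta'|\le C\kappa^{N-n}|\Delta|\qquad\text{if }\Delta'\in\mathcal P_N,\ \Delta\in\mathcal P_n,\ \Delta'\subset\Delta,\ N\ge n.\tag{7.1}$$

**The rescaled conjugacy.** Put $h_n(x)=h(\ell_nx)/\tilde\ell_n$ and
$$\delta_n=\sup_{[-s_n,1]}|h_n-\mathrm{id}|.$$
We claim that $\delta_n$ is exponentially small.

Let $\delta_{n,N}$ be the same supremum over the rescaled endpoints of $\mathcal P_N$ in $W_n$. Then $\delta_{N,N}\le\varepsilon_N$. Since $h_n(-s_nx)=-\tilde s_nh_{n+1}(x)$, the endpoints in $W_{n+1}$ contribute at most $C(\varepsilon_n+\delta_{n+1,N})$.

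Every other endpoint in $W_n$ has the rescaled form $\eta_n^k\xi_n(z)$, where $0\le k<a_n$ and $z\in[-s_n,0]$ is also a rescaled endpoint. Proposition 5.1(ii) therefore gives
$$\delta_{n,N}\le C(\varepsilon_n+\delta_{n+1,N}).$$
Using the monotonicity of $h_n$ and (7.1), we obtain
$$\delta_n\le C^{m+1}\sup_{j\ge n}\varepsilon_j+C\kappa^m\qquad\text{for every }m.$$
Taking $m$ to be a small fixed fraction of $n$ proves the claim.

**The candidate for $\log h'$.** Let $\mathcal O=\{f^j(0):j\ge0\}$. For $x\notin\mathcal O$, let $t=t_n(x)\ge0$ be the first entry time to $W_n$, and put
$$w_n(x)=\log|\tilde\ell_n/\ell_n|+\log Df^{t}(x)-\log Dg^{t}(hx).$$
The entry time is constant inside each atom of $\mathcal P_n$. The function $w_n$ extends continuously to each closed atom, and it is constant on $W_n$.

If $f^{t}x\in W_{n+1}$, then $w_{n+1}(x)-w_n(x)=\log(\tilde s_n/s_n)$. Otherwise $f^tx=\ell_n\eta_n^k(z)$ with $z\in[\eta_n(1),1]$ and $0\le k<a_n$. In that case there is the additional term
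$$\log D\eta_n^{a_n-k}(\eta_n^kz)-\log D\tilde\eta_n^{a_n-k}(\tilde\eta_n^kh_nz).$$
Applying Proposition 5.1(ii) at times $k$ and $a_n$ gives, in both cases,
$$|w_{n+1}-w_n|\le C(\varepsilon_n+\delta_n).$$
So $w_n$ converges uniformly to a bounded function $w$, and $\|w-w_n\|_\infty$ is exponentially small.

**Identifying the derivative.** Let $\Delta\in\mathcal P_n$ have entry time $t$, and put $J=f^t\Delta$. By Lemma 3.1, $|J|\asymp|\ell_n|$. Let $\Lambda:J\to hJ$ be the increasing affine bijection. Then
$$|\Lambda-h|\le C\delta_n|\tilde\ell_n|\ \text{ on }J,\qquad \log\Lambda'=\log|\tilde\ell_n/\ell_n|+O(\delta_n).$$
The map $g^{-t}\Lambda f^t$ sends $\Delta$ onto $h\Delta$. By Proposition 4.1(b), the logarithm of its derivative is $w_n+O(\delta_n)$. Therefore
$$|h\Delta|=(1+o(1))\int_\Delta e^w$$
uniformly in $\Delta$. Summing over atoms and letting $n\to\infty$ gives $h(x)=\int_0^xe^w$.

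**Continuity.** As a uniform limit of the $w_n$, the function $w$ has one-sided limits everywhere. Only finitely many of its jumps exceed any given positive size. It has no jump outside $\mathcal O$, and none at $0$.

The one-sided derivatives of $h$ are $e^{w(x\pm)}$. Differentiating $hf=gh$ shows that $w$ has the same jump at all the infinitely many points $f^j(0)$, $j\ge1$. This jump must be zero. So $w$ extends continuously to the circle, which proves (1).

**Hölder estimates.** The oscillation of $w$ on $W_n$ is exponentially small. By Lemma 3.1(d), $W_n$ contains a neighbourhood of $0$ of radius $C_f^{-1}C^{-n}$. This proves (2).

For (3), take $\Delta'\in\mathcal P_N$ and $n=\lfloor N/2\rfloor$. By Proposition 4.1(b) and (7.1), $w_n$ oscillates by at most $C\kappa^{N-n}$ on $\Delta'$. Thus the oscillation of $w$ on atoms of $\mathcal P_N$ is exponentially small in $N$.

Decomposing the entry map level by level and using Proposition 5.1(iii) gives
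$$Df^{t_N}\le C_f\prod_{n<N}Ca_n^2\le C_fC^Nq_{N+1}^2.$$
The entry map sends each atom onto an interval of length $\asymp|\ell_N|$. So every atom of $\mathcal P_N$ has length at least $C_f^{-1}C^{-N}q_{N+1}^{-2}$.

Under the hypothesis of (3), this is at least $e^{-KN}$ for some $K$ and all large $N$. Two points at distance less than $e^{-KN}$ lie in the same atom or in adjacent atoms. Hence $w$ is Hölder continuous. ∎

## 8. Proof of Theorem C

Let $\mathcal X$ be the space of lifts $\Phi$ of $C^2$ circle diffeomorphisms such that $\Phi\circ Q$ has rotation number $\rho$, with the $C^2$ topology. It is a Baire space. Its $C^\infty$ elements are dense: approximate $\Phi$, then add a small constant to restore the rotation number.

**Lemma 8.1.** *Let $\Phi_0\in\mathcal X$ be $C^\infty$, and let $\varepsilon,M>0$. There are a $C^\infty$ element $\Phi\in\mathcal X$ and a $C^\infty$ circle diffeomorphism $H$ fixing $0$ such that*
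$$H\circ\Phi_0\circ Q\circ H^{-1}=\Phi\circ Q,\qquad \|\Phi-\Phi_0\|_{C^2}<\varepsilon,\qquad \max H'>M.$$

*Proof.* Assume $\varepsilon<1$, and take the $C^2$ norm to be the maximum of the sup norms of the derivatives of order at most $2$. We make about $t^{-2}$ nearly orthogonal perturbations of size $t$.

Specifically, for small $t>0$ we construct smooth $\Phi_j$ and $H_j$, starting from $H_0=\mathrm{id}$, such that $H_j$ fixes $0$, conjugates $\Phi_0Q$ to $\Phi_jQ$, and
$$\|\Phi_j-\Phi_0\|_{C^2}<\varepsilon,\qquad \|\Phi_j''-\Phi_0''\|_{L^2}^2\le2K^2jt^2,\qquad \max\log H_j'\ge c_1jt/5.\tag{8.1}$$
Here $c_1=c_1(d)>0$ and $K=K(\Phi_0)$. The construction continues while $jt^2\le c_2$, where $c_2=c_2(\Phi_0,\varepsilon)>0$ is independent of $t$. Taking $j=\lfloor c_2/t^2\rfloor$ with $t$ small then proves the lemma.

Suppose $\Phi_j$ has been constructed, and put $f=\Phi_jQ$. Take $n$ very large, depending on all previous choices. Put $q=q_{n+1}$ and $\Delta_i=f^iI_n$ for $1\le i<q$. Since $|f^iI_{n+1}|\le C|f^iI_n|$, the intervals $\Delta_2,\dots,\Delta_{q-1}$ have total length at least a universal constant, which we call $2c_1$.

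*Choice of coefficients.* Call $i\in\{2,\dots,q-1\}$ *good* if $|\Phi_j''-\Phi_0''|\le\varepsilon/2$ on $\Phi_j^{-1}\Delta_i$. For the remaining $i$ in this range, uniform continuity gives $|\Phi_j''-\Phi_0''|>\varepsilon/4$ throughout $\Phi_j^{-1}\Delta_i$. By (8.1) and Chebyshev's inequality, the good intervals have total length at least $c_1$ if $c_2$ is small.

Let $i_*$ be the largest index such that the good intervals with $i\le i_*$ carry at most half of their total length. Put $t_i=t$ for good $i\le i_*$, put $t_i=-t'$ for good $i>i_*$, and put $t_i=0$ otherwise. Choose $t'\in[0,t]$ so that $\sum t_i|\Delta_i|=0$. The partial sums $b_i=\sum_{l\le i}t_l|\Delta_l|$ then satisfy
$$b_1=b_{q-1}=0,\qquad b_{i_*}\ge c_1t/3.$$

*The perturbation.* Fix a smooth vector field compactly supported in $(0,1)$, with a zero at which its derivative is $1$. Transport it affinely to $\Delta_1$, and then by $f^{i-1}$ to a field $Y_i$ on $\Delta_i$. Let $z_i=f^{i-1}z_1$ be the corresponding zero. By the $C^3$ part of Proposition 4.1(b), the fields $Y_i$ have $C^2$ norm at most $C$ after rescaling to $[0,1]$.

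Let $\hat h$ be the time-$b_i$ map of $Y_i$ on each $\Delta_i$, and the identity elsewhere. Then $\hat hf\hat h^{-1}=k\circ f$, where $k$ is the time-$t_i|\Delta_i|$ map of $Y_i$ on each $\Delta_i$, and the identity elsewhere. Set
$$\Phi_{j+1}=k\circ\Phi_j,\qquad H_{j+1}=\hat h\circ H_j.$$

*Verification of (8.1).* We have $|k''|\le Ct$, and $k\to\mathrm{id}$ in $C^1$ as $n\to\infty$. So $\Phi_{j+1}\to\Phi_j$ in $C^1$, and $|\Phi_{j+1}''-\Phi_j''|\le Kt$ for a suitable $K=K(\Phi_0)$. This difference vanishes outside the $\Phi_j$-preimages of the good intervals. The first inequality in (8.1) follows if $Kt<\varepsilon/2$.

The difference $\Phi_{j+1}''-\Phi_j''$ is bounded, and its primitive tends uniformly to zero. It therefore tends weakly to zero in $L^2$. Its inner product with $\Phi_j''-\Phi_0''$ tends to zero, which gives the second inequality.

For the third, consider the nonempty open set
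$$U=H_j\big(\{\log H_j'>\max\log H_j'-c_1t/20\}\big).$$
By minimality, there is $N$, independent of $n$, such that every $f$-orbit segment of length $N$ meets $U$. Hence $z_i\in U$ for some $i$ with $|i-i_*|\le N$. For large $n$,
$$\log\hat h'(z_i)=b_i\ge c_1t/4.$$
Thus $\max\log H_{j+1}'\ge\max\log H_j'+c_1t/5$. ∎

*Proof of Theorem C.* Fix a smooth critical circle map $g$ with rotation number $\rho$. For $\Phi\in\mathcal X$, let $h_\Phi$ be the conjugacy from $g$ to $\Phi Q$ fixing $0$. Let $\mathcal X_M$ be the set of $\Phi$ for which $h_\Phi$ is $M$-Lipschitz. This set is closed, because the condition can be tested on pairs of points of the dense critical orbit.

Suppose $\mathcal X_M$ has nonempty interior, and choose a smooth $\Phi_0$ in that interior. By Theorem A, $h_{\Phi_0}$ is a $C^1$ diffeomorphism. Lemma 8.1 gives $\Phi$ arbitrarily close to $\Phi_0$ for which $h_\Phi=H\circ h_{\Phi_0}$ is not $M$-Lipschitz. This is a contradiction.

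By Baire's theorem, $h_\Phi$ is not Lipschitz for a residual set of $\Phi\in\mathcal X$. A $C^1$ conjugacy must match the critical points. Moreover, by Theorem A, every $C^{2+\alpha}$ critical circle map of criticality $d$ and rotation number $\rho$ is $C^1$ conjugate to $g$. So for these $\Phi$, the map $\Phi Q$ is not $C^1$ conjugate to any of them. ∎
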